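\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\title[$L$-values along split prime extensions]{On the divisibility of $L$-values of elliptic curves and Bianchi forms along split prime $\mathbb{Z}_p$-extensions of imaginary quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fM}{\mathfrak{M}}
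\newcommand{\fa}{\mathfrak{a}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bl}{\mathbf{l}}

\begin{document}

\begin{abstract}
Let $K$ be an imaginary quadratic field, $\fp$ a split prime of $K$ above $p$, and $f$ a cuspidal newform of weight two over $K$. We study the algebraic parts of the central $L$-values of $f$ twisted by characters of $\fp$-power conductor. We show that for every prime $\ell\ne p$ the non-zero ones have bounded $\ell$-adic valuation, and that for a set of primes $\ell$ of density one they are all $\ell$-adic units. This is an analogue of Washington's theorem which applies to elliptic curves without complex multiplication, where elliptic units are not available. The main tool is a van der Corput inequality for the action of a congruence subgroup of $\SL_2(\Z/p^n\Z)$ on the projective line. The proof depends on the effective equidistribution theorem of Lindenstrauss, Mohammadi and Yang, whose proof has so far appeared only in outline.
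\end{abstract}

\maketitle

\section{Introduction}\label{secintro}

Let $K\subseteq\C$ be an imaginary quadratic field with ring of integers $\cO$. We fix a prime number $p$ which splits in $K$ and a prime $\fp$ above $p$, and identify $K_\fp$ with $\Q_p$. Let $\cG$ be the ray class group of $K$ modulo $\fp^\infty$, and $\Delta$ its torsion subgroup. The quotient $\cG/\Delta\simeq\Z_p$ is the Galois group of the split prime $\Z_p$-extension $K_\infty/K$. We denote by $\Xi$ the set of characters of $\cG$ of finite order which are ramified at $\fp$.

For abelian extensions of $K$, the class groups along $K_\infty$ are controlled by elliptic units. Ohshita \cite{Oh} proved that, under mild conditions on the character, the Kolyvagin derivatives of these units determine the pseudo-isomorphism class of the Iwasawa module. Results of this kind express a module in terms of special elements. To learn how large the module is, one still has to know how divisible the special elements, or the corresponding $L$-values, can be. For Hecke characters of $K$ this is known. Gillard \cite{Gi} and Schneps \cite{Sc} proved the vanishing of the $\mu$-invariant, and Lamplugh \cite{La} proved an analogue of Washington's theorem \cite{Wa} at primes $\ell\ne p$. Their proofs follow the method of Sinnott (see \cite{Si}), and need rational functions on a CM elliptic curve. In this article we consider primes $\ell\ne p$, and remove the assumption of complex multiplication.

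Let $f$ be a cuspidal newform of weight two for $\GL_2$ over $K$, of any level, with Hecke field $E_f$. There is a period $\Omega_f\in\C^\times$ such that for all $\chi\in\Xi$ the number
\[
\cL(f,\chi):=\tau(\chi)L^{(\fp)}(f,\chi,1)/\Omega_f
\]
is an integer of $E_f(\chi)$. Here $\tau(\chi)$ is the Gauss sum, and the Euler factor at $\fp$ is omitted. (See \S\ref{ssLvalue}.) The following is our main result. For the status of the one external theorem on which it depends, see Remark \ref{remLMY}.

\begin{thm}\label{thmmain}
We have $\cL(f,\chi)\ne0$ for all but finitely many $\chi\in\Xi$, and the following hold.
\begin{enumerate}[{\rm (i)}]
\item For every prime number $\ell\ne p$, the valuations of the non-zero numbers $\cL(f,\chi)$, $\chi\in\Xi$, at the primes of $\overline{\Q}$ above $\ell$ are bounded.
\item For all $\ell$ in a set of primes of density one, every non-zero $\cL(f,\chi)$ is a unit at every prime above $\ell$.
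\end{enumerate}
\end{thm}

There is no condition on the size of $p$, on the class number of $K$, or on the residual representations of $f$. The assertions do not change if $\Omega_f$ is multiplied by a non-zero algebraic number.

\begin{cor}\label{corE}
Let $A$ be an elliptic curve over $\Q$ which does not have complex multiplication by $K$, and $\Omega^{\pm}_A$ its real and imaginary periods. Then the assertions of Theorem \ref{thmmain} hold for the algebraic numbers $L(A/K,\chi,1)/\Omega^+_A\Omega^-_A$.
\end{cor}

Theorem \ref{thmmain} follows from a statement in which no prime $\ell$ appears.

\begin{thm}\label{thmtrace}
Let $E$ be a number field containing $E_f$ and the roots of unity of order $2p\cdot\#\Delta$. For $\chi\in\Xi$, let $\fa(\chi)$ be the ideal of $\cO_E$ generated by
\[
[E(\chi):E]^{-1}\,\Tr_{E(\chi)/E}\bigl(\chi(g)^{-1}\cL(f,\chi)\bigr)\qquad(g\in\cG).
\]
Then there is a constant $C$ such that $\fa(\chi)$ is non-zero and has norm at most $C$ for all but finitely many $\chi\in\Xi$.
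\end{thm}

Let us recall related work. Non-vanishing modulo $\ell$ of some twists was obtained from modular symbols by Ash and Stevens \cite{AS} over $\Q$, and by Namikawa \cite{Na} over imaginary quadratic fields. Twists of prime power conductor were studied by Kim and Sun \cite{KS} over $\Q$, and by Kwon \cite{Kw} for Bianchi forms. As far as we know, these works do not reach all but finitely many twists for general $p$. The difficulty is that the traces in Theorem \ref{thmtrace} are sums of $\#\Delta$ modular symbols, whose arguments differ by irrational $p$-adic factors. For anticyclotomic twists, Vatsal \cite{Va} and Cornut--Vatsal \cite{CV} separated the corresponding terms by Ratner's theorem. There each term is the value of a fixed function at one point. Here it is an integral along a geodesic whose length tends to infinity, so their argument does not apply. Recently Geng and Zhai \cite{GZ} used the archimedean size of such sums over $\Q$ to prove that $\mu=0$ for large $p$. For fixed $\ell$ and growing conductor, however, the sums become much larger than $\ell$.

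Our strategy is as follows.
\begin{enumerate}[(I)]
\item If $\fa(\chi)$ has large norm, then by Minkowski's theorem there are \emph{small} real cusp forms for which a sum of modular symbols is always an integer. We exponentiate this relation, and cut each geodesic into two long outer parts and a short middle part.
\item A small cusp form defines a multiplier system with a small Laplace eigenvalue, as in the work of Petridis and Risager \cite{PR}. Together with effective equidistribution, this shows that the mean of the product of the middle parts decays very slowly.
\item Each outer part is almost invariant under a unipotent element which is $p$-adically close to the identity. Modulo the conductor, these elements generate a nilpotent group of bounded class. A differencing argument, modelled on the induction schemes of Bergelson \cite{Be} and Leibman \cite{Le}, then shows that the mean of the product of the outer parts decays faster. This contradicts (I) and (II).
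\end{enumerate}

\begin{rem}\label{remLMY}
In the steps (II) and (III) we use \cite{LMY} Theorem 1.1, which is recalled as Theorem \ref{thmLMY} below. The paper \cite{LMY} states this theorem and outlines its proof, but defers the full details to a later publication. The three results stated above depend on it.
\end{rem}

\begin{rem}
Our method does not prove the vanishing of the $\mu$-invariant at $\ell=p$, and it does not decide whether a given small prime $\ell$ has the property in Theorem \ref{thmmain} (ii). In view of the Birch and Swinnerton-Dyer conjecture, Corollary \ref{corE} is the analytic counterpart of the boundedness, for almost all $\ell$, of the $\ell$-part of the Tate--Shafarevich group of $A$ along $K_\infty$. We do not prove this algebraic statement.
\end{rem}

The article is organized as follows. In \S\ref{secMS} we state the key result on modular symbols, Theorem \ref{thmkey}. In \S\ref{secmult} we study small multiplier systems, in \S\ref{secequi} the joint distribution of points on horospheres, and in \S\ref{secvdC} we prove the van der Corput inequality. We prove Theorem \ref{thmkey} in \S\ref{secpfkey}, and deduce the results above in \S\ref{secpfmain}.

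\subsection*{Notation}
We write $|\cdot|$ for the complex absolute value and $|\cdot|_p$ for that of $K_\fp=\Q_p$, so $|x|_p\ge|x|^{-2}$ for non-zero $x\in\cO$. An element of $K$ has \emph{height at most $B$} if it is a quotient of two elements of $\cO$ of absolute value at most $B$. We put $e(x):=e^{2\pi ix}$ and
\[
u(x):=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad
d(y):=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
D(z):=\begin{pmatrix}z&0\\0&z^{-1}\end{pmatrix},
\]
and $D_y:=D(\sqrt y)$ for real $y>0$. Let $\mathbb{H}=\C\times\mathbb{R}_{>0}$ be the hyperbolic space, with base point $o=(0,1)$. The symbol $\E$ denotes a mean, taken with respect to Haar measure when the variable is $p$-adic. We fix a generator $\varpi$ of $\fp^{h_K}$, where $h_K$ is the class number of $K$.

\section{Modular symbols}\label{secMS}

In \S\ref{sskey} we state the key result. In \S\ref{sshalves} we fix the notation used until the end of \S\ref{secpfkey}, and describe the two ends of a modular symbol.

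\subsection{The key result}\label{sskey}
By a \emph{cusp form} we mean a closed and coclosed $1$-form $\omega$ on $\mathbb{H}$ which is invariant under a principal congruence subgroup $\Gamma(\fm)\subseteq\SL_2(\cO)$ and decays exponentially at the cusps. We denote by $\|\omega\|$ its $L^2$-norm for the invariant probability measure. A cusp form whose integrals between cusps all vanish is zero.

\begin{dfn}
Write $\fm=\fm_0\fp^b$ with $\fp\nmid\fm_0$. For $x\in\Q_p$, take $\tilde x\in\fm_0\cO[1/\varpi]$ with $\tilde x\equiv x\bmod p^b\Z_p$. It is unique modulo $\fm$. We define
\[
\{x\}_\omega:=\int_\infty^{\tilde x}\omega .
\]
This is independent of the choice of $\tilde x$ and of $\fm$.
\end{dfn}

For any $y\in K^\times$, we have
\begin{equation}\label{eqdil}
\{yx\}_\omega=\{x\}_{d(y)^*\omega}.
\end{equation}

\begin{thm}\label{thmkey}
Let $V$ be a finite dimensional space of real cusp forms, and $b\ge1$. Let $\eta_1,\dots,\eta_k\in\Z_p^\times$ be algebraic over $K$, with $\eta_i/\eta_j\notin K$ for $i\ne j$. Then there exist $\rho>0$ and $n_0$ with the following property. If $n\ge n_0$, and if $\omega_1,\dots,\omega_k\in V$ satisfy
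\begin{equation}\label{eqrel}
\sum_{j=1}^k\{\eta_ja/\varpi^n\}_{\omega_j}\in\Z\qquad\text{for all }a\in1+p^b\Z_p,
\end{equation}
then either all the $\omega_j$ vanish, or $\max_j\|\omega_j\|>\rho$.
\end{thm}

\subsection{The two ends of a symbol}\label{sshalves}
We may enlarge $b$, and take $\fm=\fm_0\fp^b$ such that $\Gamma:=\Gamma(\fm)$ is torsion free and fixes $V$. Pulling back by a power of $d(\varpi)$ changes only the $\fp$-part of the level. So by \eqref{eqdil}, after dividing the integers $n$ into finitely many residue classes, we may replace $\varpi$ by a power of itself. Hence in the proof of Theorem \ref{thmkey} we assume that
\[
\varpi=\varpi_0^2,\qquad\varpi_0\in\cO,\qquad\varpi_0\equiv1\bmod\fm_0 .
\]
We put $Q:=\varpi^n$ and $q:=|Q|^2=|Q|_p^{-1}$, and always assume that $n$ is large. Implied constants never depend on $n$ or on the forms $\omega_j$, which will have norm at most $1$.

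Fix a left invariant Riemannian metric on $\SL_2(\C)$, and put $\cX:=\Gamma\backslash\SL_2(\C)$. For a function $\Psi$ on $\SL_2(\C)$, let $\|\Psi\|_\Lip$ be the sum of $\sup|\Psi|$ and the Lipschitz constant of $\Psi$. We write $g\Psi:=\Psi(\cdot\,g)$, so that $\|g\Psi\|_\Lip\ll\|g\|^2\|\Psi\|_\Lip$. If $\Psi$ is left invariant under $u(\fm)$, we put
\[
\Psi[x,Y]:=\Psi\bigl(u(\widetilde{x/Q})\,D_{Y/|Q|}\bigr)\qquad(x\in\Z_p,\ Y>0).
\]
This depends only on $x$ modulo $Qp^b$. For $z\in\fm_0$ we have
\begin{equation}\label{eqshift}
\Psi[x+z,Y]=\bigl(u(z')\Psi\bigr)[x,Y],\qquad z':=\frac{z\,|Q|}{YQ}.
\end{equation}

For a real cusp form $\omega$ on $\Gamma$, we define
\[
s_\omega(g):=e\Bigl(\int_\infty^{go}\omega\Bigr).
\]
Then $s_\omega(\gamma g)=\psi_\omega(\gamma)s_\omega(g)$ for a unitary character $\psi_\omega$ of $\Gamma$ which is trivial on $u(\fm)$. We have $\|s_\omega\|_\Lip\ll1+\|\omega\|_\infty$.

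\begin{lem}\label{lemend}
Let $\eta\in\Z_p^\times$. There is an element $\gamma\in\SL_2(\cO)$, depending on $n$ and $\eta$, such that
\[
e(\{x/Q\}_\omega)\,\overline{s_\omega[x,1/T]}=\overline{s_{\gamma^*\omega}[-1/x,T]}
\]
for all $T>0$ and all $x\in\eta+p^b\Z_p$.
\end{lem}

\begin{proof}
Take $x_1,x_2\in\fm_0$ with $x_1\equiv x$ and $x_2\equiv x^{-1}$ modulo $Q\fp^b$, and put
\[
\gamma:=\begin{pmatrix}x_1&(x_1x_2-1)/Q\\Q&x_2\end{pmatrix}\in\SL_2(\cO).
\]
The class of $\gamma$ modulo $\fm$, and hence the form $\gamma^*\omega$, does not depend on $x$. The matrix $\gamma$ sends $\infty$ to $x_1/Q$, and $(-x_2/Q,\,T/|Q|)$ to $(x_1/Q,\,1/(T|Q|))$. The lemma follows by integrating $\omega$ between these two images.
\end{proof}

\section{Small multiplier systems}\label{secmult}

In this section, we fix $\omega\in V$ of sufficiently small norm, and put $s:=s_\omega$ and $\vartheta:=\pi^2\|\omega\|^2\le1/16$. Functions on $\SL_2(\C)$ which transform under $\Gamma$ by $\psi_\omega$ and are square integrable on $\cX$ form a unitary representation, with inner product $\langle\ ,\ \rangle$.

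\begin{lem}\label{lemcoeff}
Let $g\in\SL_2(\C)$, and let $r$ be the distance from $o$ to $go$. Then $\langle gs,s\rangle$ is real, and
\[
\langle gs,s\rangle\ge\tfrac12e^{-8\vartheta r}-(1+2r)e^{-r},\qquad
|\langle gs,s\rangle|\le(1+2r)e^{-\vartheta r/2}.
\]
\end{lem}

\begin{proof}
Let $\mu$ be the spectral measure of the unit vector $s$ for the Laplacian twisted by $\psi_\omega$. Since $s$ is fixed by $\mathrm{SU}(2)$, we have
\[
\langle gs,s\rangle=\int\varphi_\lambda(r)\,d\mu(\lambda),\qquad
\varphi_\lambda(r)=\frac{\sinh\sigma r}{\sigma\sinh r},\quad\lambda=1-\sigma^2 .
\]
For $0\le\lambda\le1$ we have $\lambda/2\le1-\sigma\le\lambda$, so $e^{-\lambda r}\le\varphi_\lambda(r)\le(1+2r)e^{-\lambda r/2}$. For $\lambda\ge1$ we have $|\varphi_\lambda(r)|\le(1+2r)e^{-r}$. The mean of $\mu$ is $\|ds\|^2=4\vartheta$. Hence $\mu([0,8\vartheta])\ge1/2$, which gives the first inequality.

For the second one, it suffices to show that the twisted Laplacian is at least $\vartheta$. Let $\lambda_1>0$ be the spectral gap of $\Gamma\backslash\mathbb{H}$. Let $v$ be a compactly supported smooth function on $\Gamma\backslash\mathbb{H}$, with mean $v_0$. Since $\omega$ is coclosed, it is orthogonal to $dv$. Therefore
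\[
\|d(sv)\|=\|dv+2\pi iv\omega\|\ge\bigl(\|dv\|^2+4\vartheta|v_0|^2\bigr)^{1/2}-2\pi\|\omega\|_\infty\lambda_1^{-1/2}\|dv\|.
\]
For small $\omega$ this gives $\|d(sv)\|^2\ge\frac14(\lambda_1\|v-v_0\|^2+4\vartheta|v_0|^2)\ge\vartheta\|v\|^2$.
\end{proof}

Next we decompose $s$ into dyadic frequencies along horospheres. Let $z_1,z_2,\dots$ be independent random variables with a fixed smooth density supported in the unit disc of $\C$, and put $Z_i:=\sum_{l=1}^i2^{-l}z_l$. For $i\ge0$ we define
\[
\Psi_i(g):=\E\,s\bigl(g\,u(Z_i)D_{2^{-i}}\bigr),\qquad\Psi'_i:=\Psi_i-\E\,u(z_1)\Psi_i .
\]
Then $\Psi_0=s$ and $\Psi_i'=\Psi_i-D_2\Psi_{i+1}$. Hence for any $I\ge1$ we have
\begin{equation}\label{eqdyadic}
s[x,T]=\sum_{i=0}^{I-1}\Psi_i'[x,2^iT]+\Psi_I[x,2^IT].
\end{equation}

\begin{lem}\label{lemdyadic}
The following hold uniformly in $i$.
\begin{enumerate}[{\rm (i)}]
\item $\|\Psi_i\|_\Lip\ll1$ and $\|\Psi'_i\|_\Lip\ll1$.
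\item $\langle u(z)\Psi_i',\Psi_i'\rangle\ll(1+|z|)^{-1}$ for all $z\in\C$.
\item $\langle\Psi_i,\Psi_i\rangle\ll(1+i)2^{-\vartheta i}$.
\end{enumerate}
\end{lem}

\begin{proof}
For $i\ge1$, the density of $Z_i$ is supported in the unit disc and is bounded in $C^1$, uniformly in $i$.

(i) The case of $\Psi_0$ is clear. Let $g_1=1+O(\epsilon)$ with $\epsilon$ small, and $|z|\le1$. We can write $g_1u(z)=u(z^*)g_2$, where $g_2=1+O(\epsilon)$ is lower triangular, and the map $z\mapsto z^*$ is $O(\epsilon)$-close to the identity in $C^1$. For $y\le1$ we have $D_y^{-1}g_2D_y=1+O(\epsilon)$. So the change of variable $z\mapsto z^*$ gives $\Psi_i(gg_1)=\Psi_i(g)+O(\epsilon)$. The bound for $\Psi_i'$ follows.

(ii) Put $F(z):=\langle u(z)\Psi_i,\Psi'_i\rangle$. If $|z|\ge2$ and $|z_1|\le1$, then $u(z+z_1)=D(y)u(z)D(y)^{-1}$ with $y=1+O(|z|^{-1})$. By (i) we obtain $F(z+z_1)=F(z)+O(|z|^{-1})$. The inner product in question is $\E(F(z)-F(z+z_1))$.

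(iii) We have $\langle\Psi_i,\Psi_i\rangle=\E\langle u(2^i(Z_i-Z_i^*))s,s\rangle$, where $Z_i^*$ is an independent copy of $Z_i$. The distance from $o$ to $u(z)o$ lies between $2\log|z|$ and $2\log(1+|z|)$. So Lemma \ref{lemcoeff} gives the assertion.
\end{proof}

\section{Joint equidistribution}\label{secequi}

In \S\ref{ssLMY} we recall the theorem of Lindenstrauss, Mohammadi and Yang. In \S\ref{sshoro} we apply it to the points at which the functions $\Psi[x,Y]$ are evaluated.

\subsection{Effective equidistribution}\label{ssLMY}
Put $K_S:=\C\times\Q_p$, and let $\Gamma_S\subseteq\SL_2(\cO[1/\varpi])$ be the principal congruence subgroup of level $\fm_0$. By strong approximation, $\cX$ is the quotient of $\Gamma_S\backslash\SL_2(K_S)$ by the principal congruence subgroup of level $p^b$ of $\SL_2(\Z_p)$.

Fix $J\ge1$ and $\theta_1,\dots,\theta_J\in\{\eta_1,\dots,\eta_k\}$, where repetitions are allowed. We put $G:=\SL_2(K_S)^J$ and $X:=\Gamma_S^J\backslash G$. Let $H$ be the image of the embedding
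\[
\iota\colon\SL_2(\Q_p)\longrightarrow G;\quad g\longmapsto\bigl(d(\theta_j)\,g\,d(\theta_j)^{-1}\bigr)_j .
\]
Distances, volumes of orbits and the injectivity radius $\mathrm{inj}(x)\le1$ are taken with respect to a fixed left invariant metric on $G$. An orbit is \emph{periodic} if it is closed and has finite volume. The following is the special case we need, with the group acting on the right and with $R$ on a multiplicative scale.

\begin{thm}[\cite{LMY} Theorem 1.1]\label{thmLMY}
There is a constant $A$ with the following property. Let $x_0\in X$, $R\ge(2/\mathrm{inj}(x_0))^A$, and let $N$ be an integer with $p^N\ge R^A$. Then at least one of the following holds.
\begin{enumerate}[{\rm (i)}]
\item For all $\varphi\in C_c^\infty(X)$, we have
\[
\Bigl|\E_{r\in\Z_p}\,\varphi\bigl(x_0\,\iota(u(r)D(p^N))\bigr)-\int_X\varphi\Bigr|\le\mathcal{S}(\varphi)R^{-1/A},
\]
where $\mathcal{S}$ is a fixed Sobolev norm.
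\item There are a proper subgroup $M$ of $G$ containing $H$, and a periodic orbit $xM$ of volume at most $R$, such that $\mathrm{dist}(x,x_0)\le(NR)^Ap^{-2N}$.
\end{enumerate}
\end{thm}

\begin{lem}\label{lemperiodic}
Let $xM$ be a periodic orbit of volume at most $R$, where $H\subseteq M\subsetneq G$. Suppose that $x$ is represented by $g=(g_{j,\infty},g_{j,p})_j$ with $\|g_{j,\infty}\|\le R$ and $g_{j,p}\in\SL_2(\Z_p)$. Then there are $i\ne j$ and a non-singular matrix $\gamma\in M_2(\cO)$ with entries $\ll R^{O(1)}$ such that
\[
(g_{i,p}d(\theta_i))^{-1}\,\gamma\,g_{j,p}d(\theta_j)
\]
is a scalar matrix.
\end{lem}

\begin{proof}
Put $M':=gMg^{-1}$ and $H':=gHg^{-1}$. Then $\Lambda:=M'\cap\Gamma_S^J$ is a lattice in $M'$. Let $\mathbf{M}$ be the identity component of its Zariski closure in $\SL_2^J$ over $K$. Since $H'$ is generated by unipotent subgroups, the Borel density theorem gives $H'\subseteq\mathbf{M}(\Q_p)$. So $\mathbf{M}$ surjects onto each factor. By Goursat's lemma it is a product of blocks, each of which is a copy of $\SL_2$ embedded diagonally in some of the factors, up to conjugation by elements of $\mathrm{PGL}_2(K)$.

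The Lie algebra of $M'\cap\mathbf{M}(\Q_p)$ is normalized by $\Lambda$, hence is an ideal, and it contains that of $H'$. So $M'\cap\mathbf{M}(\Q_p)$ is open in $\mathbf{M}(\Q_p)$. Conjugating by the diagonal elements of $H'$, we see that it contains two opposite horospherical subgroups. Hence it is all of $\mathbf{M}(\Q_p)$. As the orbit is closed, strong approximation gives $M'\supseteq\mathbf{M}(K_S)$. A closed subgroup containing $\mathbf{M}(K_S)$ is, up to the centre, a product of such blocks at each place. Since $\mathbf{M}(K_S)$ has finite covolume in $M'$, these two groups agree up to the finite centre. In particular $\mathbf{M}\ne\SL_2^J$.

Thus for some $i\ne j$ and $\gamma\in\mathrm{PGL}_2(K)$, all elements $(y_l)_l$ of $\mathbf{M}$ satisfy $y_i=\gamma y_j\gamma^{-1}$. Applied to $H'$, this shows that the matrix in the statement is scalar. In particular $\Ad(\gamma)$ is integral at $\fp$. Every block contributes $\gg1$ to the volume. Parametrizing the block of $i$ and $j$ by its $j$-th coordinate, we obtain
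\[
R\gg[\Gamma_S:\Gamma_S\cap\gamma^{-1}\Gamma_S\gamma]\cdot\|\Ad(g_{i,\infty}^{-1}\gamma g_{j,\infty})\|.
\]
The index is $\gg$ the norm of the denominator of $\Ad(\gamma)$. Hence the entries of $\Ad(\gamma)$ have height $\ll R^{O(1)}$, and $\gamma$ has a representative as required.
\end{proof}

\subsection{Points on horospheres}\label{sshoro}
Put $d_0:=[K(\eta_1,\dots,\eta_k):\Q]$ and $\varepsilon:=1/(20d_0)$. If $b_0,b_1\in\cO$ have absolute value at most $B$, then by the product formula $b_0\eta_i/\eta_j-b_1$ is zero or has $p$-adic absolute value $\gg B^{-d_0}$. Hence for large $q$ and any $y\in K$ of height at most $q^{5\varepsilon}$,
\begin{equation}\label{eqLiou}
|\eta_i/\eta_j-y|_p\le q^{-1/3}\quad\Longrightarrow\quad i=j\text{ and }y=1 .
\end{equation}

\begin{dfn}
An element $\delta\in\Z_p$ is \emph{$P$-irrational} if $|\delta-y|_p>P/q$ for every $y\in K$ of height at most $q^\varepsilon$.
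\end{dfn}

\begin{prop}\label{propequi}
There is a constant $A=A(\theta_1,\dots,\theta_J)$ with the following property. Let $Q_1=\varpi^{n_1}$, and suppose that
\[
1\le Y\le|Q_1|\le q^{\varepsilon/4},\qquad(n|Q_1|/Y)^A\le R,\qquad R^A\le q^{\varepsilon/4}.
\]
Let $\delta_1,\dots,\delta_J\in\Z_p$ be such that $\delta_i-\delta_j$ is $R^A$-irrational whenever $i\ne j$ and $\theta_i=\theta_j$. Then for any $a_1\in\Z_p$ and any functions $\Phi_j$ on $\cX$, we have
\[
\E_{a\in a_1+Q_1\Z_p}\prod_{j=1}^J\Phi_j[\theta_ja+\delta_j,Y]=\prod_{j=1}^J\int_\cX\Phi_j+O\Bigl(R^{-1/A}\prod_{j=1}^J\|\Phi_j\|_\Lip\Bigr).
\]
\end{prop}

\begin{proof}
We take $A$ large compared with the constants in Theorem \ref{thmLMY} and Lemma \ref{lemperiodic}. Put $g_\infty:=D(\varpi_0^n)D_{Y/|Q|}$. For $x\in\Z_p$, left multiplication by $u(\widetilde{x/Q})D(\varpi_0^{-n})\in\Gamma_S$ shows that $\Phi_j[x,Y]$ is the value of $\Phi_j$ at the image in $\cX$ of $\Gamma_S(g_\infty,u(-x)D(\varpi_0^n))$. Put $y_j:=\theta_ja_1+\delta_j$ and
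\[
x_0:=\Gamma_S^J\bigl(g_\infty,\,u(-y_j)D(\varpi_0^{n_1})\bigr)_j .
\]
For $a=a_1-Q_1r$, the product in the proposition is the value of $\Phi_1\otimes\dots\otimes\Phi_J$ at $x_0\,\iota(u(r)D(\varpi_0^{n-n_1}))$. We have $\varpi_0^{n-n_1}\in p^N\Z_p^\times$ with $p^{2N}=q/|Q_1|^2$, and the unit can be absorbed in the test function.

Take $\xi_j\in\fm_0$ with $\xi_j\equiv y_j\bmod Q_1\fp^b$ and $|\xi_j|\ll|Q_1|$, and put $\gamma_j:=D(\varpi_0^{-n_1})u(\xi_j)\in\Gamma_S$. Multiplying by $(\gamma_j)_j$, we obtain a representative of $x_0$ whose $p$-adic components lie in $\SL_2(\Z_p)$, and whose complex components have norm $\ll(|Q_1|/Y)^{1/2}$. So Theorem \ref{thmLMY} applies to $x_0$, $R$ and $N$.

Suppose that its alternative (i) holds. For $0<\beta<1$, take a smooth function $0\le\varphi_\beta\le1$ of compact support on $\cX^J$, with integral at least $1-\beta$ and Sobolev norm $\beta^{-O(1)}$. We apply (i) to $\varphi_\beta$, and to the product of $\varphi_\beta$ with a smoothing of $\Phi_1\otimes\dots\otimes\Phi_J$ at scale $\beta$. When $\beta$ is a small power of $1/R$, this gives the proposition.

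It remains to exclude the alternative (ii). Suppose that it holds, and let $i$, $j$ and $\gamma'$ be given by Lemma \ref{lemperiodic}. A scalar multiple $\gamma$ of $\gamma_i^{-1}\gamma'\gamma_j$ lies in $M_2(\cO)$, and has entries at most $R^A|Q_1|^2\le q^\varepsilon$. It is a scalar multiple of
\[
u(-y_i)\,d(Q_1\theta_i)\begin{pmatrix}e_1&e_2\\e_3&e_4\end{pmatrix}d(Q_1\theta_j)^{-1}u(y_j),
\]
where the middle matrix is within $R^A|Q_1|^2/q$ of the identity in $\GL_2(\Q_p)$. The lower right entry of this product is a $p$-adic unit. So the lower left entry of $\gamma$ has $p$-adic absolute value at most $R^A|Q_1|^4/q<q^{-2\varepsilon}$. It is therefore zero, and $e_3=0$.

Thus $\gamma$ acts as an affine map, whose slope $\theta_ie_1/(\theta_je_4)$ lies in $K$ and has height at most $q^\varepsilon$. By \eqref{eqLiou}, we have $\theta_i=\theta_j$ and the slope is $1$. Then $\gamma$ is the translation by $\delta_j-\delta_i+Q_1\theta_ie_2/e_4$. This is an element of $K$ of height at most $q^\varepsilon$ within $R^A/q$ of $\delta_j-\delta_i$, which contradicts our assumption.
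\end{proof}

\section{A van der Corput inequality}\label{secvdC}

In this section, we bound a correlation between functions which are almost invariant under translations of $a$, and functions which are almost invariant under translations of $1/a$. We denote by $\fM$ the ideal of $\Z_p[\tau_1,\tau_2,\dots]$ generated by the variables. For an integer $L\ge1$, an \emph{$L$-variable} is the difference of two independent uniform elements of $\{1,\dots,L\}$. It takes each value with probability at most $1/L$. We write $\mathcal{C}$ for complex conjugation.

\begin{prop}\label{propvdC}
Let $c\ge4$ be even. There exist integers $w,m$ and polynomials $\beta_1,\dots,\beta_m\in\Z_p[\tau_1,\dots,\tau_w]$, depending only on $c$ and $\eta_1,\dots,\eta_k$, with the following properties.
\begin{enumerate}[{\rm (i)}]
\item For each $i$, we have $\beta_i\equiv\eta_j^{-1}\bmod\fM^{c/2}$ for some $j$, and $\beta_i\not\equiv\eta_1^{-1}\bmod\fM^c$.
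\item Let $0\ne t\in p\Z_p$, $L\ge1$ and $\epsilon>0$. Let $F_j,G_j$ $(1\le j\le k)$ be functions on $1+t\Z_p$ which are bounded by $1$ and constant on cosets of $t^{c+1}\Z_p$. Suppose that
\[
|F_j(a+ht\eta_j^{-1})-F_j(a)|\le\epsilon,\qquad|G_j((a^{-1}+ht\eta_j)^{-1})-G_j(a)|\le\epsilon
\]
for all $a$ and all integers $|h|\le L$. Then
\[
\Bigl|\E_a\prod_{j=1}^kF_j(a)G_j(a)\Bigr|^{2^{w+m}}\ll\epsilon+\E_{\bh,\bl}\Bigl|\E_a\prod_{\nu\in\{0,1\}^m}\mathcal{C}^{|\nu|}F_1\Bigl(a+\sum_{i=1}^m\nu_il_i\,t\beta_i(t\bh)\Bigr)\Bigr|,
\]
where the entries of $\bh=(h_1,\dots,h_w)$ and $\bl=(l_1,\dots,l_m)$ are independent $L$-variables.
\end{enumerate}
\end{prop}

\subsection{Differencing}\label{ssdiff}
We use the coordinate $z=a-1\in t\Z_p$. Elements of $\SL_2(\Z_p)$ which are congruent to $1$ modulo $t$ act on $t\Z_p$ by measure preserving fractional linear transformations. The action modulo $t^{c+1}$ depends only on the matrix modulo $t^{c+1}$.

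A \emph{system} is a finite list of pairs $(B,F)$. Here $B$ is a matrix over $\Z_p[\tau_1,\tau_2,\dots]$ with $B^2=0$, and $F=F_\bh$ is a function as in (ii) which depends on integer parameters $\bh$. We require that
\[
\bigl|F_\bh\bigl((1+htB(t\bh))z\bigr)-F_\bh(z)\bigr|\le\epsilon\qquad(|h|\le L).
\]
The \emph{value} of the system is $\E_\bh|\E_z\prod F_\bh(z)|$, where the entries of $\bh$ are independent $L$-variables. The initial system consists of the pairs
\[
\Bigl(\eta_j^{-1}\begin{pmatrix}0&1\\0&0\end{pmatrix},F_j\Bigr),\qquad\Bigl(\eta_j\begin{pmatrix}-1&-1\\1&1\end{pmatrix},G_j\Bigr)\qquad(1\le j\le k).
\]

\begin{dfn}
Let $B$ be a matrix of a system. Take a new variable $\tau$, with corresponding parameter $h$, and put $U:=1+\tau B$. The \emph{step with pivot $B$} deletes all pairs whose matrix is congruent to $B$ modulo $\fM^c$. It keeps every other pair $(B',F)$, and adds its \emph{child}
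\[
\bigl(U^{-1}B'U,\ \overline{F\circ U(t\bh,th)}\bigr).
\]
\end{dfn}

The result is again a system. If $v$ and $v'$ are the values before and after the step, then
\begin{equation}\label{eqCS}
v^2\le v'+O(\epsilon).
\end{equation}
Indeed, replace $z$ by $(1+htB(t\bh))z$ and average over $1\le h\le L$. The deleted functions change by at most $\epsilon$, so they can be taken out of the average over $h$. The Cauchy--Schwarz inequality in $(\bh,z)$ and one more change of variable give \eqref{eqCS}.

The matrix of the child satisfies
\begin{equation}\label{eqchild}
U^{-1}B'U-B'=\tau U^{-1}[B',B].
\end{equation}
We shall use the following two consequences.
\begin{enumerate}[(a)]
\item If $[B',B]\equiv0\bmod\fM^r$, then the child is congruent to its parent modulo $\fM^{r+1}$.
\item If the child is congruent modulo $\fM^r$ to a matrix not involving $\tau$, then so is its parent. This follows by putting $\tau=0$.
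\end{enumerate}

\subsection{Termination}
We say that $B=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$ has \emph{depth at least $r$} if $\alpha,\gamma\in\fM^r$. We call it \emph{terminal} if it has depth at least $c-1$.

\begin{lem}\label{lemterm}
There is a finite sequence of steps with non-terminal pivots after which all matrices are terminal.
\end{lem}

\begin{proof}
Let $1\le r\le c$, and consider the class modulo $\fM^r$ of a matrix of a system. We claim that this class can be emptied by finitely many steps whose pivots lie in it. We use descending induction on $r$. For $r=c$, one step suffices by (b). For $r<c$, the members of the class fall into finitely many classes modulo $\fM^{r+1}$. In a step whose pivot lies in the class, the child of any member stays in the subclass of its parent by (a), and no other child enters the class by (b). So we can empty the subclasses one after another. This proves the claim.

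Suppose now that all matrices have depth at least $r$, where $0\le r\le c-2$. Then they commute modulo $\fM^r$. By (a), no step creates a new class modulo $\fM^{r+1}$ or refills an empty one. The matrices of depth exactly $r$ make up finitely many such classes, and we empty these by the claim. Then all matrices have depth at least $r+1$, and the lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propvdC}]
Apply Lemma \ref{lemterm} to the initial system, and let $w$ be the number of steps. The steps depend only on the matrices. Let $B_1$ be the matrix of $F_1$. It is terminal, so $(B_1,F_1)$ is never deleted. Let $\beta_1,\dots,\beta_m$ be the upper right entries of the matrices of the other pairs in the final system.

Let us show (i). At the start, no other matrix is congruent to $B_1$ modulo $\fM^c$. By (b), the first new matrix with this property would be a child of $B_1$ itself. By \eqref{eqchild} the pivot $B$ would then satisfy $[B_1,B]\equiv0\bmod\fM^{c-1}$, which means that $B$ is terminal. So no other matrix of the final system is congruent to $B_1$ modulo $\fM^c$.

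Next, let $B''$ be a terminal child of $B'$, and write the pivot as $B=\left(\begin{smallmatrix}\alpha&\beta\\\gamma&-\alpha\end{smallmatrix}\right)$. Putting variables equal to zero, we see that all ancestors of $B''$ are terminal. In particular, the upper right entry of $B'$ has constant term $\eta_j^{-1}$ for some $j$. The coefficient of $\tau$ in $B''$ is $[B',B]$, and its upper left entry must lie in $\fM^{c-2}$. This gives $\gamma\in\fM^{c-2}$. Since $\alpha^2=-\beta\gamma$, we obtain $\alpha\in\fM^{c/2-1}$. So $B''\equiv B'\bmod\fM^{c/2}$ by (a), which proves the first assertion of (i).

For the second assertion, it suffices to treat a descendant of $B_1$. Putting the later variables equal to zero, we reduce to the case $B'=B_1$. Since $\gamma\in\fM^{c-2}$, the pivot descends from the matrix of some $F_j$, so $\beta$ has non-zero constant term. If $\alpha\in\fM^{c-1}$, then $\beta\gamma=-\alpha^2$ would make $B$ terminal. Hence $\alpha\notin\fM^{c-1}$. The upper right entry of $B''$ contains the term $-2\eta_1^{-1}\alpha\tau$, which is non-zero modulo $\fM^c$. This proves (i).

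Let us show (ii). If $B$ is terminal with upper right entry $\beta$, then for $z\in t\Z_p$ we have
\[
(1+htB(t\bh))z\equiv z+ht\beta(t\bh)\bmod t^{c+1}.
\]
So the final system consists of $F_1$ and $m$ functions which are almost invariant under the translations by $ht\beta_i(t\bh)$, $|h|\le L$, respectively. Translations commute. Hence $m$ more applications of the Cauchy--Schwarz inequality as in \eqref{eqCS} remove these functions one at a time, and leave the product over $\nu$ in the statement. Together with \eqref{eqCS} for the first $w$ steps, this gives (ii).
\end{proof}

\section{Proof of Theorem \ref{thmkey}}\label{secpfkey}

Suppose that \eqref{eqrel} holds with $0<\max_j\|\omega_j\|\le\rho$. The small constant $\rho$ will be fixed at the end. After multiplying all the $\omega_j$ by the same integer and renumbering, we may assume that $\omega_1$ has the largest norm, and that $\rho/2\le\|\omega_1\|\le\rho$. There are only finitely many renumberings, so this does not affect the uniformity of our constants. We put $\vartheta:=\pi^2\|\omega_1\|^2$ and $s_j:=s_{\omega_j}$.

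\subsection{Choice of parameters}
Let $c$ be a large even integer, and put $\kappa:=1/(2c+1)$. We fix a positive integer $M_0\in\fm$, and define
\[
t:=M_0\varpi^{\lceil2\kappa n\rceil},\qquad T:=q^{2\kappa}.
\]
Then $t^{c+1}\in Q\fp^b$, and
\[
|t|\asymp q^\kappa,\qquad|t|_p\asymp q^{-2\kappa},\qquad|t^c|_p\asymp q^{-1+\kappa}.
\]
Let $I$ be the least integer with $2^I\ge T^{40k}$. Let $A_0$ be an admissible constant in Proposition \ref{propequi} for both tuples $(\eta_1,\dots,\eta_k)$ and $(\eta_1)$, and put $R_0:=q^{\varepsilon/(4A_0)}$. We fix $c$ so large that
\begin{equation}\label{eqc}
T^{40k+2}\le q^{\varepsilon/4},\qquad T^{A_0}\le R_0,\qquad T^kR_0^{-1/A_0}\le q^{-\kappa}.
\end{equation}
Now take $w$, $m$ and $\beta_i$ from Proposition \ref{propvdC}. Let $d_1$ bound the degrees of the $\beta_i$, and put
\[
L:=\lfloor q^{\kappa/(2wd_1+2)}\rfloor .
\]
None of these choices depends on $\rho$. From now on, $\E_a$ is the mean over $1+t\Z_p$.

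\subsection{The middle parts}
We define
\[
F_j(a):=s_j[\eta_ja,T],\qquad G_j(a):=e(\{\eta_ja/Q\}_{\omega_j})\,\overline{s_j[\eta_ja,1/T]},
\]
and $\Sigma:=\E_a\prod_jF_j(a)G_j(a)$. The function $\Phi_j:=(D_Ts_j)\overline{(D_{1/T}s_j)}$ is defined on $\cX$, and $\|\Phi_j\|_\Lip\ll T$. By \eqref{eqrel}, we have
\[
\Sigma=\E_a\prod_{j=1}^k\Phi_j[\eta_ja,1].
\]
We divide $1+t\Z_p$ into classes modulo a power $Q_1$ of $\varpi$ with $|Q_1|\asymp|t|$, and apply Proposition \ref{propequi} with $Y=1$ and $R=R_0$. The irrationality condition is empty, because the $\eta_j$ are distinct. By Lemma \ref{lemcoeff} with $r=2\log T$, we have $\int_\cX\Phi_j\ge\frac13T^{-16\vartheta}$. Hence by \eqref{eqc},
\begin{equation}\label{eqlower}
|\Sigma|\ge3^{-k}T^{-16k\vartheta}-O(q^{-\kappa}).
\end{equation}

\subsection{The outer parts}
We now bound $\Sigma$ from above, without using \eqref{eqrel}. For $\nu\in\{0,1\}^m$, put
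\[
\delta_\nu:=\eta_1\sum_{i=1}^m\nu_il_i\,t\beta_i(t\bh).
\]

\begin{lem}\label{lemirr}
Outside a set of $(\bh,\bl)$ of probability $O(1/L)$, the difference $\delta_\nu-\delta_{\nu'}$ is $q^{\kappa/4}$-irrational for all $\nu\ne\nu'$.
\end{lem}

\begin{proof}
Let $P$ be a polynomial in one variable over $\Q_p$, of degree at most $d_1$, and let $\|P\|$ be the largest absolute value of its coefficients. By Lagrange interpolation, we have $|P(h)|_p\ge(2L)^{-d_1}\|P\|$ for all but $d_1$ of the integers $|h|<L$. By Proposition \ref{propvdC} (i), the polynomial $t(\eta_1\beta_i(t\bh)-1)$ in $\bh$ has a coefficient of absolute value $\gg|t^c|_p$. We apply the inequality to its variables one at a time. It follows that outside a set of $\bh$ of probability $O(1/L)$,
\begin{equation}\label{eqsmallball}
|t(\eta_1\beta_i(t\bh)-1)|_p\gg L^{-wd_1}q^{-1+\kappa}\qquad\text{for all }i .
\end{equation}

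Fix such an $\bh$. Let $\nu_i\ne\nu_i'$, and fix all the entries of $\bl$ except $l_i$. It suffices to show that irrationality fails for at most one value of $l_i$. Suppose that it fails for two. By subtraction, we find $y\in K$ of height at most $q^{5\varepsilon}$ with
\[
|t(\eta_1\beta_i(t\bh)-y)|_p\le2Lq^{-1+\kappa/4}.
\]
For some $j$, we have $|\eta_1\beta_i(t\bh)-\eta_1/\eta_j|_p\le|t|_p^{c/2}\asymp q^{-c\kappa}$. As $c\kappa>1/3$, the implication \eqref{eqLiou} gives $y=1$. This contradicts \eqref{eqsmallball}, since $L^{wd_1+1}\le q^{\kappa/2}$.
\end{proof}

Let $\Psi_i$ and $\Psi_i'$ be the functions attached to $\omega_1$ in \S\ref{secmult}.

\begin{lem}\label{lemouter}
There is a constant $\sigma>0$, independent of $\rho$, such that for $0\le i<I$ we have
\[
\E_a\,\Psi'_i[\eta_1a,2^iT]\,G_1(a)\prod_{j=2}^kF_j(a)G_j(a)\ll q^{-\sigma}.
\]
\end{lem}

\begin{proof}
Put $Y:=2^iT$ and $\Psi:=\Psi_i'/2$. We apply Proposition \ref{propvdC} with $\Psi[\eta_1a,Y]$ in place of $F_1(a)$. By \eqref{eqshift}, Lemma \ref{lemend} and Lemma \ref{lemdyadic} (i), its hypotheses hold with $\epsilon\ll L|t|/T\ll q^{-\kappa/2}$. So it suffices to bound
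\[
\Pi:=\E_a\prod_{\nu}\mathcal{C}^{|\nu|}\Psi[\eta_1a+\delta_\nu,Y]
\]
by a fixed negative power of $q$, for each $(\bh,\bl)$ as in Lemma \ref{lemirr}.

Put $z:=\lceil Y/|t|\rceil t\in\fm_0$, so that $z':=z|Q|/(YQ)$ satisfies $1\le|z'|\le2$. Let $L_0\ge2$. We replace $a$ by $a+hz\eta_1^{-1}$, average over $1\le h\le L_0$, and use the Cauchy--Schwarz inequality. By \eqref{eqshift}, we obtain
\[
|\Pi|^2\le\E_h\Bigl|\E_a\prod_\nu\mathcal{C}^{|\nu|}\Theta_h[\eta_1a+\delta_\nu,Y]\Bigr|,\qquad\Theta_h:=\Psi\cdot\overline{u(hz')\Psi},
\]
where $h$ is an $L_0$-variable. The multiplier cancels in $\Theta_h$, so $\Theta_h$ is a function on $\cX$. By Lemma \ref{lemdyadic}, we have $\|\Theta_h\|_\Lip\ll L_0^2$ and $\int_\cX\Theta_h\ll(1+|h|)^{-1}$.

Let $A$ be the constant in Proposition \ref{propequi} for the tuple $(\eta_1,\dots,\eta_1)$ of length $J=2^m$, and put $R:=q^{\kappa/(4A)}$. Let $Q_1$ be the least power of $\varpi$ with $|Q_1|\ge Y$. Then $|Q_1|/Y$ is bounded, $|Q_1|\le q^{\varepsilon/4}$ by \eqref{eqc}, and $1+t\Z_p$ is a union of classes modulo $Q_1$. So Proposition \ref{propequi} gives
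\[
|\Pi|^2\ll L_0^{-1}\log L_0+L_0^{2J}R^{-1/A}.
\]
The lemma follows on taking $L_0$ to be a small power of $R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmkey}]
We insert the decomposition \eqref{eqdyadic} of $F_1$ into $\Sigma$. For the last term, we apply Proposition \ref{propequi} to $|\Psi_I|^2$, with $J=1$, $R=R_0$ and $|Q_1|\asymp Y=2^IT$. By Lemma \ref{lemdyadic}, this gives
\[
\E_a\bigl|\Psi_I[\eta_1a,2^IT]\bigr|^2\ll T^{-40k\vartheta}\log q+q^{-\kappa}.
\]
We may assume that $\sigma\le\kappa/2$. Combining this with Lemma \ref{lemouter} and \eqref{eqlower}, we obtain
\[
T^{-16k\vartheta}\ll\bigl(T^{-20k\vartheta}+q^{-\sigma}\bigr)\log q .
\]
Now fix $\rho$ so small that \S\ref{secmult} applies and $32k\kappa\pi^2\rho^2\le\sigma/2$. Then $T^{16k\vartheta}\le q^{\sigma/2}$ and $\vartheta\ge\pi^2\rho^2/4$, so
\[
1\ll\bigl(T^{-k\pi^2\rho^2}+q^{-\sigma/2}\bigr)\log q .
\]
This is false for all $n$ beyond a bound which does not depend on the $\omega_j$.
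\end{proof}

\section{Proof of Theorem \ref{thmmain}}\label{secpfmain}

In \S\ref{ssLvalue} we recall the relation between $L$-values and modular symbols. In \S\ref{sstrace} we prove Theorem \ref{thmtrace}, and in \S\ref{ssend} we deduce Theorem \ref{thmmain} and Corollary \ref{corE}. Here $\varpi$ is again a generator of $\fp^{h_K}$.

\subsection{$L$-values}\label{ssLvalue}
For the facts in this subsection, see for instance \cite{Hi} and \cite{Wi}. Let $\mathbb{A}_f$ be the ring of finite adeles of $K$, and $\mathfrak{n}$ the level of $f$. To each $g\in\GL_2(\mathbb{A}_f)$, the newform $f$ attaches a complex cusp form $\omega_g$. We have $\gamma^*\omega_{\gamma g}=\omega_g$ for $\gamma\in\GL_2(K)$. The form $\omega_g$ is unchanged when $g$ is multiplied on the right by an element of $\GL_2(\widehat{\cO})$ whose bottom row is $(0,1)$ modulo $\mathfrak{n}$. The Fourier coefficient of $\omega_{d(y)}$ of index $\alpha\in K^\times$ is a non-zero multiple of the Hecke eigenvalue of $f$ at the ideal $\alpha y\mathfrak{d}$, where $\mathfrak{d}$ is the different of $K$.

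By multiplicity one and the Manin--Drinfeld theorem, we can scale $f$ so that the integrals of all the $\omega_g$ between cusps lie in $\cO_{E_f}$. Applying an embedding $\varsigma\colon E_f\to\C$ to these integrals gives the corresponding integrals for cusp forms $\omega_g^\varsigma$, which belong to the conjugate newform.

We regard $\cG$ as the quotient of $\mathbb{A}_f^\times$ by $K^\times$ and the units away from $\fp$. Let $U_n\subseteq\cG$ be the image of $1+p^n\Z_p\subseteq K_\fp^\times$. For $n=h_Kn'+r$ with $0\le r<h_K$, we put $x_n:=p^{-r}\varpi^{-n'}\in K_\fp\subseteq\mathbb{A}_f$. The Mellin transform formula says that there is a constant $\Omega_f$ such that
\begin{equation}\label{eqBirch}
\cL(f,\chi)=\sum_{y\in\cG/U_n}\chi(y)\int_\infty^0\omega_{d(y)u(-x_n)}
\end{equation}
for all $\chi\in\Xi$ of conductor $\fp^n$. This fixes our normalization of $\Omega_f$ and $\tau(\chi)$. Other conventions for the Gauss sum differ by a root of unity.

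\subsection{Traces}\label{sstrace}

\begin{lem}\label{lemeta}
For each $\delta\in\Delta$, take a representative $y_\delta\in\mathbb{A}_f^\times$ whose $\fp$-component $\eta_\delta$ is a unit, with $y_1=1$. Then $\eta_\delta$ is algebraic over $K$, and $\eta_\delta/\eta_{\delta'}\notin K$ for $\delta\ne\delta'$.
\end{lem}

\begin{proof}
The idele $y_\delta^{\#\Delta}$ is the product of an element of $K^\times$ and a unit away from $\fp$. So $\eta_\delta^{\#\Delta}\in K^\times$. If $\eta_\delta/\eta_{\delta'}\in K$, then $\delta/\delta'$ has a representative $y$ with $y_\fp=1$. In the same factorization of $y^{\#\Delta}$, the element of $K^\times$ must be $1$. Hence $y$ is a unit away from $\fp$, and $\delta=\delta'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmtrace}]
Let $p^b$ be the number of $p$-power roots of unity in $E$. Let $\chi$ have conductor $\fp^n$, with $n$ large. The normalized trace of $\chi(y)$ to $E$ is $\chi(y)$ if $\chi(y)\in E$, and zero otherwise. The first case occurs exactly when $y\in\Delta\times U_{n-b}$. So by \eqref{eqBirch}, the generator of $\fa(\chi)$ attached to $g\in\cG$ is
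\[
S(g)=\sum_{y\in\Delta U_{n-b}/U_n}\chi(y)\int_\infty^0\omega_{d(gy)u(-x_n)}=\sum_{\delta\in\Delta}\chi(\delta)\int_\infty^0\tilde\omega_{d(gy_\delta)u(-x_n)} .
\]
Here we have put
\[
\tilde\omega_{g}:=\sum_{j\bmod p^b}\zeta^j\,\omega_{g\,u(j/p^b)},
\]
where $u(j/p^b)\in\GL_2(K_\fp)$, and $\zeta\in E$ is a primitive $p^b$-th root of unity depending on $\chi$.

If $y_0$ is an idele with $\fp$-component $1$, then $p^{-b}\tilde\omega_{d(y_0)}$ consists of those Fourier terms of $\omega_{d(y_0)}$ whose index $\alpha$ lies in a certain invertible class modulo $\fp^b$. For each $\zeta$, we fix such an $\alpha$, and an idele $y_0$ with $\fp$-component $1$ and $\alpha y_0\mathfrak{d}=\cO$. Then $\tilde\omega_{d(y_0)}\ne0$.

Let $a\in1+p^b\Z_p$. We have $d(y_0ay_\delta)u(-x_n)=u(-\eta_\delta ax_n)d(y_0y_\delta)d(a)$, and $\tilde\omega_{g\,d(a)}=\tilde\omega_g$. Approximating the adele $\eta_\delta ax_n$ by an element of $K$ and using \eqref{eqdil}, we obtain
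\[
S(y_0a)=\sum_{\delta\in\Delta}\{\eta_\delta a/\varpi^{n'}\}_{\Omega_\delta},\qquad\Omega_\delta:=\chi(\delta)\,d(p^{-r})^*\tilde\omega_{d(y_0y_\delta)} .
\]
As $\chi$ varies, only finitely many tuples $(\Omega_\delta)_\delta$ occur, and always $\Omega_1\ne0$.

The integrals of $\Omega_\delta$ between cusps lie in $E$. Their images under an embedding $\varsigma\colon E\to\C$ are the integrals of a cusp form $\Omega_\delta^\varsigma$. For $\xi\in E$, we put
\[
\omega_{\delta,\xi}:=\sum_\varsigma\varsigma(\xi)\Omega_\delta^\varsigma .
\]
This form has rational integrals between cusps, so it is real. All the forms $\omega_{\delta,\xi}$ lie in a finite dimensional space $V$ independent of $\chi$. We have $\|\omega_{\delta,\xi}\|\ll\max_\varsigma|\varsigma(\xi)|$, and
\[
\Tr_{E/\Q}\bigl(\xi S(y_0a)\bigr)=\sum_{\delta\in\Delta}\{\eta_\delta a/\varpi^{n'}\}_{\omega_{\delta,\xi}} .
\]

Let $\fa$ be any non-zero ideal of $\cO_E$ containing $\fa(\chi)$. By Minkowski's theorem, there is a non-zero $\xi\in\fa^{-1}$ all of whose conjugates are $\ll(N\fa)^{-1/[E:\Q]}$. Since the trace form is non-degenerate, after multiplying $\xi$ by an element of a fixed basis of $\cO_E$ we may assume that $\omega_{1,\xi}\ne0$. The traces above are integers for all $a$. By Lemma \ref{lemeta}, Theorem \ref{thmkey} applies, and gives $(N\fa)^{-1/[E:\Q]}\gg\rho$ as soon as $n'\ge n_0$. So $N\fa$ is bounded. Hence $\fa(\chi)$ is non-zero and has bounded norm.
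\end{proof}

\subsection{End of the proof}\label{ssend}

\begin{proof}[Proof of Theorem \ref{thmmain}]
The non-vanishing is contained in Theorem \ref{thmtrace}. Let $E_0$ be the smallest field allowed in that theorem, and put $N_0:=[E_0:\Q]!$. For large $b$, let $\mathcal{P}_b$ be the set of primes $\ell\ne p$ with $\ell^{N_0}\not\equiv1\bmod p^{b+1}$, and put $E:=E_0(\mu_{p^b})$. Every $\ell\ne p$ lies in $\mathcal{P}_b$ for large $b$, and the density of $\mathcal{P}_b$ tends to $1$ as $b\to\infty$.

Let $\lambda$ be a prime of $E$ above $\ell\in\mathcal{P}_b$. Its residue field contains no primitive $p^{b+1}$-th root of unity. So $\lambda$ is inert in $E(\mu_{p^\infty})$, which contains every $E(\chi)$. Since $[E(\chi):E]$ is a power of $p$, it follows that
\[
\ord_\lambda\cL(f,\chi)\le\ord_\lambda\fa(\chi).
\]
By Theorem \ref{thmtrace}, outside a finite subset of $\Xi$ depending only on $b$, the right hand side is bounded, and it vanishes when $\ell>C$. This proves (i). The finitely many remaining non-zero values are divisible by only finitely many primes. Hence all but finitely many $\ell\in\mathcal{P}_b$ have the property in (ii). Letting $b\to\infty$, we obtain (ii).
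\end{proof}

\begin{proof}[Proof of Corollary \ref{corE}]
The base change $f$ to $K$ of the newform of $A$ is cuspidal. By Shimura's theorem on Rankin products \cite{Sh}, the numbers in the corollary are algebraic. Since some $\cL(f,\chi)$ is non-zero, the ratio $\Omega_f/\Omega_A^+\Omega_A^-$ is algebraic. The Gauss sums are units outside $p$, and the Euler factor at $\fp$ is trivial for all but finitely many $\chi$. So the corollary follows from Theorem \ref{thmmain}.
\end{proof}

\end{document}
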